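\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\rad}{\mathrm{rad}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Large data radial half-wave maps]{Large data global regularity and scattering for radial half-wave maps in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35B40, 37K10, 47B35}
\keywords{half-wave maps, supercritical equations, scattering, Hankel operators}

\begin{abstract}
The half-wave maps problem from $\R^{3+1}$ to $S^2$ is energy supercritical. We prove that its radial solutions are nevertheless global, keep their regularity and scatter, for data of any size in the critical space $H^{3/2}$ or in any smoother Sobolev space. In fact, the radial flow is conjugate to the free half-wave flow by a homeomorphism of the whole radial energy space. For smooth localised data, global regularity and scattering persist under small non-radial perturbations.
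\end{abstract}

\maketitle

\section{The problem}

A \emph{half-wave map} is a map $u:\R^{n+1}\to S^2\subset\R^3$ which satisfies
\begin{equation}\label{eq:hwm}
\partial_tu=u\times\Lambda u,\qquad \Lambda=(-\triangle)^{\frac12}.
\end{equation}
We consider maps that approach a point $p$ at spatial infinity, and we read $\Lambda u$ as $\Lambda(u-p)$. After a rotation, $p=(0,0,1)$. If we identify the tangent plane $\R^2\times\{0\}$ with $\C$, then the linearisation at $p$ is the free half-wave equation $\partial_t\psi=i\Lambda\psi$. The mass $\|u-p\|_{L^2}^2$ and the energy $\|u-p\|_{\dot H^{1/2}}^2$ are formally conserved, whereas the scaling $u(\lambda t,\lambda x)$ preserves the $\dot H^{n/2}$ norm. The problem is thus supercritical for $n\geq2$, and by a full derivative for $n=3$.

Equation \eqref{eq:hwm} arises from long range spin chains and from the theory of half-harmonic maps \cite{ZS,LS}. Krieger and Sire \cite{KS} turned it into a perturbation of the wave maps system, and proved global regularity for $n\geq5$ when the data are small in $\dot B^{n/2}_{2,1}$. Kiesenhofer and Krieger \cite{KK} reached $n=4$. Small critical Sobolev data in high dimensions were treated by Liu \cite{Liu} and by Reyes Farina and Schikorra \cite{RS}. For $n=3$, Marsden \cite{Ma} proved global regularity when the data are small in a critical Besov norm involving angular derivatives and weights. She also notes that small radial data are within reach of the methods of \cite{KK}. All of these results are perturbative. As far as we know, there is no global regularity theorem for large data in any dimension $n\geq2$, with or without symmetry.

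In the energy critical case $n=1$ the equation is completely integrable. G\'erard and Lenzmann found a Lax pair \cite{GL1} and an explicit formula \cite{GL2}, and constructed the flow in the energy space on the circle \cite{GL3}. The corresponding result on the line is announced in \cite{GL3} and is proved by Tang and Tian in \cite{TT}. The higher dimensional problem is usually regarded as non-integrable; see for instance the introduction of \cite{GL3}.

We shall show that the three dimensional problem is integrable for \emph{radial} maps, that is, for maps which depend only on $t$ and $r=|x|$. This leads to a complete description of the large data dynamics. From now on $n=3$, and
\[
\cM^s=\{u:\R^3\to S^2\ \text{radial}:\ u-p\in H^s\},\qquad \cM^\infty=\bigcap_s\cM^s,
\]
where $\cM^s$ carries the $H^s$ distance. Multiplication is continuous from $H^{1/2}\times H^{-1/2}$ to $H^{-3}$. Hence \eqref{eq:hwm} makes sense in distributions for $u\in C(I;\cM^{1/2})$, and solutions are understood in this way.

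\begin{thm}\label{thm:Main}
Let $s\geq\frac32$ and let $u_0\in\cM^s$ be arbitrary. Then \eqref{eq:hwm} has a global solution $u\in C(\R;\cM^s)$ with $u(0)=u_0$. It is unique in $C(I;\cM^{3/2})$ for every interval $I\ni0$, and $u(t)\in\cM^s$ depends continuously on $(t,u_0)$. Moreover $\sup_t\|u(t)-p\|_{H^s}<\infty$, and there is $\psi\in H^s_{\rad}(\R^3;\C)$ such that
\begin{equation}\label{eq:scatter}
\lim_{t\to\pm\infty}\big\|u(t)-p-e^{it\Lambda}\psi\big\|_{H^s}=0.
\end{equation}
In particular, if $u_0\in\cM^\infty$, then $u$ is smooth on $\R^{3+1}$.
\end{thm}

The same $\psi$ serves in both time directions, so the scattering operator is the identity. (For rational solutions on the line a similar phenomenon is known \cite{Oh}.) Behind Theorem~\ref{thm:Main} lies a global linearisation of the flow, which is valid even at the supercritical regularity of the energy.

\begin{thm}\label{thm:Conj}
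There is a bijection $\Phi:\cM^{1/2}\to H^{1/2}_{\rad}(\R^3;\C)$, with
\[
\|\Phi(u)\|_{L^2}=\|u-p\|_{L^2},\qquad \|\Phi(u)\|_{\dot H^{1/2}}=\|u-p\|_{\dot H^{1/2}},
\]
such that the following holds for $s=\frac12$ and for every $s\geq\frac32$.
\begin{enumerate}
\item[(i)] $\Phi$ is a homeomorphism from $\cM^s$ onto $H^s_{\rad}(\R^3;\C)$.
\item[(ii)] For every $\psi\in H^s_{\rad}(\R^3;\C)$, the map $u(t)=\Phi^{-1}(e^{it\Lambda}\psi)$ solves \eqref{eq:hwm} and satisfies \eqref{eq:scatter}.
\end{enumerate}
\end{thm}

Thus $\cM^\infty$ is dense in $\cM^{1/2}$, and the smooth flow has a unique continuous extension to $\cM^{1/2}$. This extension conserves mass and energy, and all of its orbits scatter. We also obtain open sets of large data without symmetry.

\begin{thm}\label{thm:Stab}
Let $u^\circ_0\in\cM^\infty$ with $u^\circ_0-p\in W^{5,6/5}$. There is $\epsilon>0$ with the following property. Let $u_0:\R^3\to S^2$ be any map, radial or not, such that $u_0-p\in H^\infty=\bigcap_mH^m$ and
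\[
\|u_0-u^\circ_0\|_{H^7}+\|u_0-u^\circ_0\|_{W^{5,6/5}}<\epsilon.
\]
Then \eqref{eq:hwm} has a unique global solution $u\in p+C(\R;H^\infty)$ with $u(0)=u_0$. There are $\psi_\pm\in H^\infty$ such that $u(t)-p-e^{it\Lambda}\psi_\pm\to0$ in every $H^m$ as $t\to\pm\infty$.
\end{thm}

The starting point is an identity special to radial functions on $\R^3$: the commutator of a multiplication operator with differentiation in the frequency $|\xi|$ is a Hankel operator. The map $\Phi$ conjugates this Hankel operator by a unitary operator. The conservation laws which result do not control the critical norm. We control it instead by a resolvent estimate, which shows that the unitary operator is bounded on a Sobolev space of order greater than $\frac12$, uniformly in time.

Several tools are borrowed. The matrix form of the equation comes from \cite{GL1}. Our Lax pair and the formula \eqref{eq:explicit} below are counterparts of those in \cite{GL1,GL2}, and formulae of this kind go back to \cite{Ge}. The link between such formulae and the strong stability of a semigroup (Lemma~\ref{lem:output}) is a half-line version of the stability principle of \cite{GL3}; see also \cite{TT}. The reconstruction of a Hankel operator from a stable semigroup is an idea from \cite{MPT}, and Hankel operators provide a nonlinear Fourier transform for the cubic Szeg\H{o} equation \cite{GG}. We prove what we need in each case.

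\begin{rem}
Our bound for $\sup_t\|u(t)-p\|_{H^s}$ depends on $u_0$; we do not show that it depends only on the norm of $u_0$. Nor do we claim uniqueness of weak solutions in $\cM^{1/2}$, or persistence of $H^s$ regularity for $\frac12<s<\frac32$. General large data without symmetry are not covered.
\end{rem}

\begin{rem}
The target matters. In terms of $w=u_1+iu_2$, equation \eqref{eq:hwm} gives
\begin{equation}\label{eq:w}
\partial_tw=i(u_3\Lambda w-w\Lambda u_3).
\end{equation}
The same equation with $u_3=\sqrt{1+|w|^2}$ defines half-wave maps into the hyperbolic plane \cite{GL1,Liu}. For real $\mu\neq0$ put
\begin{gather*}
\nu=t^2+\mu,\qquad q=r^2+1-\nu,\qquad D=q^2+4\nu,\\
w=4|\mu|^{\frac12}\,\frac{q+2it}{D},\qquad u_3=1-\frac{8\mu}{D}.
\end{gather*}
Then $u_3^2+\operatorname{sgn}(\mu)|w|^2=1$ and $D=\prod_\pm\big(r^2+(1\pm\sqrt{-\nu})^2\big)$. Since $\Lambda(r^2+\lambda^2)^{-1}=2\lambda(r^2+\lambda^2)^{-2}$ for $\Re\lambda>0$, we find for $\nu>-1$ that
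\[
\Lambda\frac1D=\frac{4q-q^2+4\nu}{D^2},\qquad \Lambda\frac qD=\frac{2q^2-8\nu+8q\nu}{D^2},
\]
and \eqref{eq:w} follows by substitution. For $\mu>0$ these are global solutions with values in $S^2$. For $\mu\leq-1$ the target is hyperbolic, and $u(t)-p\in H^\infty$ for $t<t_*=-\sqrt{-1-\mu}$. But $u_3(t,0)=1+8|\mu|(1+\nu)^{-2}\to\infty$ as $t\uparrow t_*$. So smooth radial half-wave maps into the hyperbolic plane can blow up in finite time.
\end{rem}

\section{Passage to an operator equation}

With a map $u$ we associate the matrices
\[
U=\begin{pmatrix}u_3&\bar w\\ w&-u_3\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V=U-J.
\]
Maps into $S^2$ correspond to functions with $U=U^*$, $U^2=1$ and $\operatorname{tr}U=0$, and \eqref{eq:hwm} becomes
\begin{equation}\label{eq:matrix}
\partial_tV=-\tfrac i2[U,\Lambda V].
\end{equation}

For a radial function $F$ on $\R^3$ and $\xi>0$, let $\tilde F(\xi)=\xi\widehat F(\xi)/(2\pi^2)$, so that
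\[
F(r)=\int_0^\infty\tilde F(\xi)\,\frac{\sin r\xi}{r}\,d\xi.
\]
The map $F\mapsto\tilde F$ commutes with complex conjugation and turns $\Lambda$ into multiplication by $\xi$. Up to a constant factor, it is unitary from $L^2_{\rad}(\R^3;\C^2)$ onto $\cH=L^2(\R_+;\C^2)$. We identify operators on these two spaces. The space $H^s_{\rad}$ corresponds to $\cH^s$, with norm $\|f\|_s=\|(1+\xi)^sf\|$, where $\|\cdot\|$ is the norm of $\cH$. We use the same notation for $2\times2$ matrix valued functions, with the Frobenius norm. Operators act on these column by column.

Let $T_af(\xi)=f(\xi+a)$, $a\geq0$, be the left shift on $\cH$. Its generator is $\partial=d/d\xi$, with domain $\cD=\{f\in\cH:f'\in\cH\}$. The adjoint of $\partial$ is $-\partial$ on $\cD_0=\{f\in\cD:f(0)=0\}$. For $\Re z>0$ we put
\[
R(z)=(z-\partial)^{-1}=\int_0^\infty e^{-za}T_a\,da,\qquad \ell_zf=\int_0^\infty e^{-z\xi}f(\xi)\,d\xi,
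\]
and we note that $\ell_zf=(R(z)f)(0)$ and $\ell_zT_a^*=e^{-za}\ell_z$.

For a matrix valued $g\in\cH^{1/2}$, define the Hankel operator
\[
\Gamma_gf(\xi)=\int_0^\infty g(\xi+\eta)f(\eta)\,d\eta.
\]
The function $\Gamma_gf$ is continuous and bounded by $\|g\|\|f\|$. We have $T_a\Gamma_g=\Gamma_gT_a^*$, and $\Gamma_g$ is self-adjoint exactly when $g$ is Hermitian. Integrating the square of the kernel gives
\begin{equation}\label{eq:HS}
\|\Gamma_g\|_{\HS}=\|\xi^{\frac12}g\|,\qquad \|T_a\Gamma_g\|_{\HS}\leq(1+a)^{\frac12-s}\|g\|_s\quad(s\geq\tfrac12).
\end{equation}
Given $s\geq\frac12$, we always write $\alpha=\frac s2-\frac14$ and $\rho(\xi)=(1+\xi)^\alpha$. Since $\int_0^\zeta\rho(\xi)^2\rho(\zeta-\xi)^2d\xi\sim\zeta(1+\zeta)^{2s-1}$, we have
\begin{equation}\label{eq:normequiv}
\|g\|_s\sim\|g\|+\|\rho\Gamma_g\rho\|_{\HS}.
\end{equation}
Here $\rho X\rho$ denotes the operator with kernel $\rho(\xi)X(\xi,\eta)\rho(\eta)$.

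The dimension enters through the identity
\[
\frac{\sin r\zeta}{r}\cdot\frac{\sin r\eta}{r}=\frac12\int_{|\zeta-\eta|}^{\zeta+\eta}\frac{\sin r\xi}{r}\,d\xi.
\]
The condition that $\xi,\eta,\zeta$ be the sides of a triangle is symmetric. Hence, for radial $V,F$ with $g=\tilde V$ and $f=\tilde F$, we get
\begin{equation}\label{eq:product}
\widetilde{VF}(\xi)=\frac12\int_0^\infty\!\!\int_{|\xi-\eta|}^{\xi+\eta}g(\zeta)f(\eta)\,d\zeta\,d\eta=\int_0^\xi(\Gamma_gT_af)(\xi-a)\,da,
\end{equation}
where we substituted $\zeta=\xi+\eta-2a$. By density this holds for all $V\in H^{1/2}$ and $F\in L^2$. It lets us recognise multiplication operators.

\begin{lem}\label{lem:mult}
Let $V\in H^{1/2}_{\rad}$ be matrix valued, let $g=\tilde V$, and let $U$ be a bounded operator on $\cH$. Then $U$ is multiplication by $J+V$ if and only if
\begin{equation}\label{eq:char}
U\cD\subset\cD,\qquad[\partial,U]f=\Gamma_gf\quad\text{and}\quad(Uf)(0)=Jf(0)\quad\text{for }f\in\cD.
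\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:product}, $U$ is multiplication by $J+V$ if and only if
\begin{equation}\label{eq:U}
(Uf)(\xi)=Jf(\xi)+\int_0^\xi(\Gamma_gT_af)(\xi-a)\,da
\end{equation}
for all $f$ in the dense set $\cD$. Formula \eqref{eq:U} gives the boundary condition in \eqref{eq:char}, as well as
\begin{equation}\label{eq:TU}
[T_b,U]=\int_0^bT_{b-a}\Gamma_gT_a\,da.
\end{equation}
Differentiation at $b=0$ yields the rest of \eqref{eq:char}. Conversely, \eqref{eq:char} implies \eqref{eq:TU}, as one sees by differentiating $a\mapsto T_{b-a}UT_af$ for $f\in\cD$. Apply \eqref{eq:TU} to $f\in\cD$ and evaluate the resulting continuous functions at $0$. This gives \eqref{eq:U} with $\xi=b$.
\end{proof}

Now let $u\in\cM^{1/2}$ and $g=\tilde V$. Since $U^2=1$, the lemma shows that
\begin{equation}\label{eq:anti}
U\Gamma_g+\Gamma_gU=0.
\end{equation}
We introduce
\begin{equation}\label{eq:B}
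Bf=\int_0^\infty T_a^*UT_af\,da.
\end{equation}
This is well defined on each interval $(0,L)$, because only $a<L$ contributes there. Inserting \eqref{eq:U}, we find
\[
Bf(\xi)=\xi Jf(\xi)+\int_0^\xi a\,(\Gamma_gT_af)(\xi-a)\,da.
\]
In the variables of \eqref{eq:product} we have $a=\frac12(\xi+\eta-\zeta)$. On the physical side this means that
\begin{equation}\label{eq:Bphys}
BF=\tfrac12\big(\Lambda(UF)+U\Lambda F-(\Lambda V)F\big).
\end{equation}
Indeed, the terms bilinear in $(V,F)$ agree for smooth functions, and in both formulae they are continuous from $H^{1/2}\times H^{1/2}$ to $H^{-3}$. Finally $UV=-VJ$, so \eqref{eq:Bphys} gives $BV=\frac12[U,\Lambda V]$. Thus the radial half-wave maps equation is equivalent to
\begin{equation}\label{eq:final}
\partial_tg=-iBg.
\end{equation}

\section{Technical preliminaries}

Let $M$ be a bounded skew-adjoint operator on $\cH$, and let $Z_M(a)$ be the semigroup generated by $\partial+M$ on $\cD$. It satisfies
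\begin{equation}\label{eq:Duhamel}
Z_M(a)=T_a+\int_0^aT_{a-b}MZ_M(b)\,db.
\end{equation}
We call $M$ \emph{stable} if $Z_M(a)\to0$ strongly as $a\to\infty$. For $f\in\cD$ we define the continuous function
\[
(O_Mf)(a)=(Z_M(a)f)(0).
\]
Since $2\Re\langle(\partial+M)f,f\rangle=-|f(0)|^2$, we have
\begin{equation}\label{eq:balance}
\|f\|^2=\|Z_M(a)f\|^2+\int_0^a|O_Mf|^2.
\end{equation}
Hence $O_M$ extends to a contraction on $\cH$, and $O_MZ_M(a)=T_aO_M$. The operators $Z_M(a)^*$ are isometries, because their generator $-\partial-M$ is skew-symmetric on $\cD_0$.

\begin{lem}\label{lem:output}
\emph{(a)} For $f\in\cH$ and $L>0$,
\begin{equation}\label{eq:O}
O_Mf=f+\int_0^LT_a^*MZ_M(a)f\,da\qquad\text{on }(0,L).
\end{equation}

\emph{(b)} If $M$ is stable, then $W=O_M$ is unitary, and
\begin{equation}\label{eq:W}
W\cD=\cD,\qquad W(\partial+M)W^*=\partial,\qquad(Wf)(0)=f(0)\quad\text{for }f\in\cD.
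\end{equation}
Conversely, for any $M$, a unitary operator $W$ which satisfies \eqref{eq:W} equals $O_M$.

\emph{(c)} If $M_j\to M$ in norm and $M$ is stable, then $O_{M_j}\to O_M$ strongly.
\end{lem}

\begin{proof}
(a) We may assume that $f\in\cD$. The resolvent $R_M(z)$ of $\partial+M$ satisfies $R_M=R(1+MR_M)$, whence
\[
\ell_zO_Mf=(R_M(z)f)(0)=\ell_zf+\ell_zMR_M(z)f.
\]
This is also the Laplace transform of $f+\int_0^\infty T_a^*MZ_M(a)f\,da$.

(b) By \eqref{eq:balance}, $W$ is an isometry. We have $T_aWZ_M(a)^*f=Wf$ and $\|WZ_M(a)^*f\|=\|Wf\|$, which forces $WZ_M(a)^*f=T_a^*Wf$. So the range of $W$ is invariant under all $T_a$ and $T_a^*$, and hence under multiplication by $1_{(0,\delta)}=1-T_\delta^*T_\delta$. If $y$ is orthogonal to the range and $f\in\cD$, it follows that
\[
\frac1\delta\int_0^\delta\big\langle y(a+\xi),Wf(\xi)\big\rangle_{\C^2}\,d\xi=0.
\]
Letting $\delta\to0$, we get $y(a)\perp f(0)$ at each Lebesgue point $a$. Since $f(0)$ is arbitrary, $y=0$. Thus $W$ is unitary, and \eqref{eq:W} follows from the definition and from $WZ_M(a)W^*=T_a$. Conversely, \eqref{eq:W} gives, for $f\in\cD$,
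\[
Wf(a)=(T_aWf)(0)=(WZ_M(a)f)(0)=O_Mf(a).
\]

(c) We have $\|Z_{M_j}(a)-Z_M(a)\|\leq a\|M_j-M\|$. By (a), $O_{M_j}f\to O_Mf$ in $L^2(0,L)$ for every $L$. Since $\|O_{M_j}f\|\leq\|f\|=\|O_Mf\|$, the convergence holds in $\cH$.
\end{proof}

Let $g\in\cH^{1/2}$ be Hermitian and let $\Sigma$ be a self-adjoint unitary operator on $\cH$. We call the pair $(g,\Sigma)$ \emph{admissible} if, for some $c\in\{0,1\}$,
\[
\Sigma\Gamma_g=-\Gamma_g\Sigma,\qquad\Sigma\cD\subset\cD,\qquad[\partial,\Sigma]=c\,\Gamma_g\ \text{ on }\cD.
\]
The next lemma is the reason why no smallness is needed.

\begin{lem}\label{lem:stable}
Let $(g,\Sigma)$ be admissible and let $M=\pm\frac12\Gamma_g\Sigma$. Then $M$ is skew-adjoint and stable. The function $O_Mg$ is Hermitian and belongs to $\cH^{1/2}$, and
\begin{equation}\label{eq:conj}
O_M\Gamma_gO_M^*=\Gamma_{O_Mg}.
\end{equation}
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma_g$, $Z=Z_M$ and $O=O_M$. We have $M^*=-M$, $M\Gamma=\Gamma M^*$ and $[M,\Sigma]=\pm\Gamma$. From $T_a\Gamma=\Gamma T_a^*$ we see that $\Gamma\cD_0\subset\cD$, and that $(\partial+M)\Gamma=\Gamma(\partial+M)^*$ on $\cD_0$. Also $[\partial+M,\Sigma]=(c\pm1)\Gamma$ on $\cD$. The integrated forms of these relations are
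\begin{equation}\label{eq:two}
Z(a)\Gamma=\Gamma Z(a)^*,\qquad[Z(a),\Sigma]=(c\pm1)\int_0^aZ(a-b)\Gamma Z(b)\,db.
\end{equation}

As $Z(a)^*$ is an isometry, the operators $Q_a=Z(a)^*Z(a)$ are orthogonal projections. They decrease to a projection $Q$, and $\|Z(a)f\|\to\|Qf\|$. We must show that $Q=0$. Since $Z(b)Q_{a+b}=Q_aZ(b)$, the projection $Q$ commutes with $Z(b)$. On the range of $Q$, the operator $Z(b)$ is unitary.

First, the first identity in \eqref{eq:two} gives
\[
(1-Q)\Gamma Q=(1-Q)\Gamma Z(a)^*Z(a)Q=Z(a)(1-Q)\Gamma Z(a)Q.
\]
The right side tends to zero in norm, because $Z(a)(1-Q)\to0$ strongly and $\Gamma$ is compact. As $\Gamma$ is self-adjoint, it commutes with $Q$.

Next, the second identity in \eqref{eq:two} now shows that $Q[Z(a),\Sigma](1-Q)=0$. In other words, $X=Q\Sigma(1-Q)$ commutes with $Z(a)$. Therefore
\[
\|Xf\|=\|Z(a)Xf\|=\|XZ(a)(1-Q)f\|\to0,
\]
so $X=0$ and $\Sigma$ commutes with $Q$.

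It follows that $Q$ commutes with $M$, and hence with $\partial$ and $T_a$. On the range of $Q$ the operator $\partial=(\partial+M)-M$ is skew-adjoint, so $T_a$ is isometric there. But $T_a\to0$ strongly. Thus $Q=0$, $M$ is stable, and $O$ is unitary.

Finally, let $f\in\cD_0$. We use \eqref{eq:two}, the relation $g=g^*$, and the unitarity of $O$ applied to the columns of $g$:
\begin{align*}
(O\Gamma f)(a)&=(\Gamma Z(a)^*f)(0)=\int_0^\infty g^*\,Z(a)^*f\,d\eta\\
&=\int_0^\infty(Og)^*\,T_a^*Of\,d\eta=\int_0^\infty(Og)(a+\eta)^*\,Of(\eta)\,d\eta.
\end{align*}
So the self-adjoint Hilbert--Schmidt operator $O\Gamma O^*$ has kernel $(Og)(\xi+\eta)^*$. The remaining claims follow.
\end{proof}

\section{Weighted estimates}

Throughout this section $(g,\Sigma)$ is admissible and $M=\pm\frac12\Gamma_g\Sigma$. For $\Re z>0$ the operator $1-R(z)M$ has the inverse $1+R_M(z)M$. The action of $O_M$ on $\cH^\gamma$ is governed by
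\[
\kappa(M)=\sup_{\Re z>0}\big\|(1-R(z)M)^{-1}\big\|.
\]

\begin{prop}\label{prop:weighted}
Let $s\geq\frac32$ and $K\geq1$. There are $\gamma>\alpha=\frac s2-\frac14$ and $C$, depending only on $s$ and $K$, such that the bounds $\|g\|_s\leq K$ and $\kappa(M)\leq K$ imply
\[
\|O_Mf\|_\gamma\leq C\|f\|_\gamma.
\]
\end{prop}

\begin{proof}
For a bounded continuous function $y:\R_+\to\cH$, put
\[
(\cK y)(a)=\int_0^aT_{a-b}My(b)\,db.
\]
The Laplace transform in $a$ turns $1-\cK$ into $1-R(z)M$. We apply Plancherel's theorem on the lines $\Re z=\delta$ and let $\delta\downarrow0$. With $L^2_a=L^2(\R_+;\cH)$, this gives
\begin{equation}\label{eq:Planch}
\|y\|_{L^2_a}\leq K\|(1-\cK)y\|_{L^2_a}.
\end{equation}
We shall take $\gamma=\beta+\frac12$ with $\beta>0$. Let $f\in\cH^\gamma$, $y(a)=Z_M(a)f$ and $y_0(a)=T_af$. Then $(1-\cK)y=y_0$ by \eqref{eq:Duhamel}, and $\|y_0\|_{L^2_a}=\|\xi^{1/2}f\|$. So $y\in L^2_a$. With the bounded weight $m(a)=(1+\epsilon\min(a,L))^\beta$, where $0<\epsilon\leq1$, we have
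\begin{gather*}
(1-\cK)(my)=my_0+\cK'(my),\\
(\cK'x)(a)=\int_0^a\Big(\frac{m(a)}{m(b)}-1\Big)T_{a-b}Mx(b)\,db.
\end{gather*}
By \eqref{eq:HS}, $\|T_aM\|\leq K(1+a)^{\frac12-s}$. We claim that $\beta$ and $\epsilon$ can be chosen, depending only on $s$ and $K$, so that $\gamma>\alpha$ and $\|\cK'\|\leq\frac1{2K}$ on $L^2_a$ for all $L$.

\medskip
\emph{(1): The case $s>\frac32$.} Take $\beta=\frac34(s-\frac32)$, so that $\gamma>\alpha$. For $b\leq a$ we have $1\leq m(a)/m(b)\leq(1+\epsilon(a-b))^\beta$. By Young's inequality,
\[
\|\cK'\|\leq K\int_0^\infty\big((1+\epsilon a)^\beta-1\big)(1+a)^{\frac12-s}\,da.
\]
Since $\beta<s-\frac32$, this tends to zero with $\epsilon$.

\medskip
\emph{(2): The case $s=\frac32$.} Here $\alpha=\frac12$, so any $\beta>0$ gives $\gamma>\alpha$. Take $\epsilon=1$, and use $m(a)/m(b)\leq(a/b)^\beta$ and $\|T_{a-b}M\|\leq K/(a-b)$. The substitution $b=\theta a$ and Minkowski's inequality give
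\[
\|\cK'\|\leq K\int_0^1\frac{\theta^{-\beta}-1}{1-\theta}\,\theta^{-\frac12}\,d\theta,
\]
which tends to zero with $\beta$.

\medskip
This proves the claim. We apply \eqref{eq:Planch} to $my$, absorb the term $\cK'(my)$, and let $L\to\infty$. The result is
\[
\int_0^\infty(1+a)^{2\beta}\|Z_M(a)f\|^2\,da\lesssim_{s,K}\int_0^\infty(1+a)^{2\beta}\|T_af\|^2\,da.
\]
To conclude, note that $\|Z_M(a)f\|=\|T_aO_Mf\|$, and that by Fubini's theorem every $f\in\cH$ satisfies
\[
\|f\|_\gamma^2=\|f\|^2+2\gamma\int_0^\infty(1+a)^{2\beta}\|T_af\|^2\,da.\qedhere
\]
\end{proof}

Critical regularity is enough to make $\kappa(M)$ finite.

\begin{lem}\label{lem:kappa}
Assume that $g\in\cH^{3/2}$.

\emph{(a)} On the half plane $\Re z>0$, the norm $\|R(z)\Gamma_g\|$ is bounded by $\|\xi^{3/2}g\|$ and tends to zero as $|z|\to\infty$.

\emph{(b)} We have $\kappa(M)<\infty$.

\emph{(c)} Let $(g_j,\Sigma_j)$ be admissible pairs with $g_j\to g$ in $\cH^{3/2}$ and $\Sigma_j\to\Sigma$ strongly. Define $M_j$ with the same sign as $M$. Then $\sup_j\kappa(M_j)<\infty$.
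\end{lem}

\begin{proof}
(a) Note that $g\in L^1$. For $\Re z\geq0$, let $N(z)$ be the Hankel operator of the function $\int_0^\infty e^{-za}g(\xi+a)\,da$. It equals $R(z)\Gamma_g$ when $\Re z>0$. The function is dominated by $\int_\xi^\infty|g|$, and Hardy's inequality gives
\[
\|N(z)\|_{\HS}^2\leq\int_0^\infty\xi\Big(\int_\xi^\infty|g|\Big)^2d\xi\leq\int_0^\infty\xi^3|g|^2\,d\xi.
\]
By dominated convergence and the Riemann--Lebesgue lemma, $N(z)$ is continuous in Hilbert--Schmidt norm on the closed half plane, and vanishes at infinity.

(b) In view of this, it suffices to show that $1\mp\frac12N(z)\Sigma$ is invertible when $\Re z=0$. Since $N(z)$ is compact, injectivity is enough. As $\partial$ is closed, $N(z)$ maps $\cH$ into $\cD$ and $(z-\partial)N(z)=\Gamma_g$ also for $\Re z=0$. So if $f=\pm\frac12N(z)\Sigma f$, then $f\in\cD$ and $(\partial+M)f=zf$. Hence $Z_M(a)f=e^{za}f$, and $f=0$ by Lemma~\ref{lem:stable}.

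(c) The operators $N(z)^*$ are compact and form a set which is precompact in norm. Therefore $\|N(z)(\Sigma_j-\Sigma)\|=\|(\Sigma_j-\Sigma)N(z)^*\|\to0$ uniformly in $z$. Together with the Hardy estimate for $g_j-g$, this shows that $R(z)M_j\to R(z)M$ in norm, uniformly in $z$. The claim follows from (b) and a Neumann series.
\end{proof}

The last lemma of this section turns operator bounds into convergence of Hankel operators.

\begin{lem}\label{lem:converge}
Let $s\geq\frac12$, let $g_j\to g$ in $\cH^s$, and let $W_j,W$ be unitary operators on $\cH$ with $W_j\to W$ strongly. If $s>\frac12$, assume that the $W_j$ are uniformly bounded on $\cH^\gamma$ for some $\gamma>\alpha$. Then the operators $\rho W_j\Gamma_{g_j}W_j^*\rho$ are Hilbert--Schmidt, and they converge to $\rho W\Gamma_gW^*\rho$ in Hilbert--Schmidt norm.
\end{lem}

\begin{proof}
By interpolation and density, the $W_j$ are uniformly bounded on $\cH^\alpha$ and converge strongly there. (If $s=\frac12$, then $\alpha=0$ and this is the hypothesis.) In other words, $Y_j=\rho W_j\rho^{-1}$ converges strongly on $\cH$ to $Y=\rho W\rho^{-1}$. By \eqref{eq:normequiv}, $X_j=\rho\Gamma_{g_j}\rho$ converges to $X=\rho\Gamma_g\rho$ in Hilbert--Schmidt norm. Approximating $X$ by operators of finite rank, we see that $Y_jX_jY_j^*\to YXY^*$ in that norm.
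\end{proof}

\section{The linearising transformation}

For $\psi\in H^{1/2}_{\rad}(\R^3;\C)$ we put
\[
h_\psi=\begin{pmatrix}0&\overline{\tilde\psi}\\ \tilde\psi&0\end{pmatrix}.
\]
These are exactly the Hermitian elements of $\cH^{1/2}$ which anticommute with $J$.

\begin{prop}\label{prop:Phi}
There is a bijection $\Phi:\cM^{1/2}\to H^{1/2}_{\rad}(\R^3;\C)$ with the following property. If $\psi=\Phi(u)$, $h=h_\psi$ and $g=\tilde V$, then $\Theta=O_{\frac12\Gamma_hJ}$ is unitary, and
\begin{equation}\label{eq:Theta}
g=\Theta h,\qquad U=\Theta J\Theta^*,\qquad\Gamma_g=\Theta\Gamma_h\Theta^*,\qquad\Theta^*=O_{-\frac12\Gamma_gU}.
\end{equation}
The map $\Phi$ satisfies the norm identities and part \emph{(i)} of Theorem~\ref{thm:Conj}.
\end{prop}

\begin{proof}
\emph{The direct map.} Let $u\in\cM^{1/2}$. By Lemma~\ref{lem:mult} and \eqref{eq:anti}, the pair $(g,U)$ is admissible with $c=1$. Put $M=-\frac12\Gamma_gU$ and $h=O_Mg$. Then $[\partial+M,U]=0$, so $U$ commutes with $Z_M(a)$. For $f\in\cD$ the boundary condition in \eqref{eq:char} gives
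\[
(O_MUf)(a)=(UZ_M(a)f)(0)=J(O_Mf)(a).
\]
Thus $O_MUO_M^*=J$. By Lemma~\ref{lem:stable}, $h$ is Hermitian and $O_M\Gamma_gO_M^*=\Gamma_h$. Now \eqref{eq:anti} shows that $\Gamma_h$, and hence $h$, anticommutes with $J$. So $h=h_\psi$ for a unique $\psi$, and we define $\Phi(u)=\psi$.

Let $M'=\frac12\Gamma_hJ$. Then $O_MMO_M^*=-M'$, and \eqref{eq:W} gives $O_M^*(\partial+M')O_M=\partial$. By the converse in Lemma~\ref{lem:output}(b), $O_M^*=O_{M'}$. This proves \eqref{eq:Theta}. In particular $\Phi$ is injective. The norm identities follow from $\|h\|=\|g\|$ and $\|\Gamma_h\|_{\HS}=\|\Gamma_g\|_{\HS}$.

\medskip
\emph{The inverse map.} Given $\psi$, let $h=h_\psi$. The pair $(h,J)$ is admissible with $c=0$. Put $M'=\frac12\Gamma_hJ$ and $\Theta=O_{M'}$, and define $g=\Theta h$ and $U=\Theta J\Theta^*$. By \eqref{eq:W} and \eqref{eq:conj}, we have $U\cD=\cD$, $(Uf)(0)=Jf(0)$, and
\[
[\partial,U]=\Theta[\partial+M',J]\Theta^*=\Theta\Gamma_h\Theta^*=\Gamma_g.
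\]
By Lemma~\ref{lem:mult}, $U$ is multiplication by $J+V$, where $\tilde V=g\in\cH^{1/2}$. Since $U$ is self-adjoint and unitary, so is the matrix $J+V(x)$ for almost every $x$. Its trace $\varphi$ belongs to $H^{1/2}$ and takes values in $\{0,\pm2\}$. Hence
\[
\|\varphi(\cdot+y)-\varphi\|_{L^1}\leq\|\varphi(\cdot+y)-\varphi\|_{L^2}^2=o(|y|)\qquad\text{as }y\to0.
\]
So $\nabla\varphi=0$ and $\varphi=0$. Thus $U$ comes from a map $u\in\cM^{1/2}$. With $M=-\frac12\Gamma_gU=-\Theta M'\Theta^*$, we have $\Theta^*(\partial+M)\Theta=\partial$. Therefore $\Theta^*=O_M$, and $\Phi(u)=\psi$.

\medskip
\emph{Regularity and continuity.} Let $s=\frac12$ or $s\geq\frac32$, and let $u_j\to u$ in $\cM^s$. The functions $U_j$ are uniformly bounded and converge in measure, so $U_j\to U$ strongly as operators. Since $\Gamma_{g_j}\to\Gamma_g$ in norm and $\Gamma_g$ is compact, $M_j=-\frac12\Gamma_{g_j}U_j$ converges to $M$ in norm. By Lemma~\ref{lem:output}(c), $O_{M_j}\to O_M$ strongly, and so $h_j\to h$ in $\cH$. If $s\geq\frac32$, then Lemma~\ref{lem:kappa}(c) and Proposition~\ref{prop:weighted} bound the $O_{M_j}$ uniformly on some $\cH^\gamma$ with $\gamma>\alpha$. Now Lemma~\ref{lem:converge}, \eqref{eq:conj} and \eqref{eq:normequiv} show that $h_j,h\in\cH^s$ and that $h_j\to h$ in $\cH^s$. Thus $\Phi$ maps $\cM^s$ continuously into $H^s_{\rad}$. The same argument, applied to the pairs $(h_j,J)$, treats $\Phi^{-1}$.
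\end{proof}

\section{Proof of Theorems~\ref{thm:Main} and~\ref{thm:Conj}}

Let $s=\frac12$ or $s\geq\frac32$. Fix $\psi\in H^s_{\rad}$ and put $u(t)=\Phi^{-1}(e^{it\Lambda}\psi)$, so that $u\in C(\R;\cM^s)$. Let $h=h_\psi$, and let $E_t$ be multiplication by $e^{-it\xi J}$. The matrix which corresponds to $e^{it\Lambda}\psi$ is $h(t)=E_th$. Since $h$ anticommutes with $J$, we have $\Gamma_{h(t)}=E_t\Gamma_hE_t^*$. We write
\[
M_t=\tfrac12\Gamma_{h(t)}J=E_tM_0E_t^*,\qquad\Theta_t=O_{M_t},\qquad g(t)=\Theta_tE_th,
\]
and we record that
\begin{equation}\label{eq:E}
E_t^*\partial E_t=\partial-itJ,\qquad E_t^*T_aE_t=e^{-itaJ}T_a,\qquad M_0J=-JM_0.
\end{equation}

\medskip
\emph{(1): The map $u$ solves the equation.} The unitary operator $W_t=\Theta_tE_t\Theta_0^*$ preserves $\cD$ and boundary values. By \eqref{eq:W}, \eqref{eq:Theta} and \eqref{eq:E},
\[
W_t^*\partial W_t=\Theta_0E_t^*(\partial+M_t)E_t\Theta_0^*=\Theta_0(\partial+M_0-itJ)\Theta_0^*=\partial-itU(0).
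\]
So $W_t=O_{-itU(0)}$ by Lemma~\ref{lem:output}(b), and we obtain the explicit formula
\begin{equation}\label{eq:explicit}
g(t)=O_{-itU(0)}\,g(0).
\end{equation}
We insert this into \eqref{eq:O} and use $\|Z_{-itU(0)}(a)-T_a\|\leq a|t|$. Recalling \eqref{eq:B}, we get
\[
\|g(t)-g(0)+itB(0)g(0)\|_{L^2(0,L)}\leq t^2L^2\|g(0)\|.
\]
The same argument applies with any initial time. Hence \eqref{eq:final} holds in $L^2(0,L)$ for all $t$ and $L$. Its right side is continuous in $t$ with values in $\cH^{-3}$. Integrating in time and letting $L\to\infty$, we see that $u$ solves \eqref{eq:hwm}.

\medskip
\emph{(2): The operators $G_t=E_t^*\Theta_tE_t$ tend strongly to $1$ as $|t|\to\infty$.} Fix $f\in\cH$ and $L>0$, and put $y_t(a)=e^{itaJ}E_t^*Z_{M_t}(a)E_tf$. By \eqref{eq:E}, the formulae \eqref{eq:Duhamel} and \eqref{eq:O} become
\begin{align}
y_t(a)&=T_af+\int_0^aT_{a-b}\,e^{2itbJ}M_0\,y_t(b)\,db,\label{eq:y}\\
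G_tf&=f+\int_0^LT_b^*\,e^{2itbJ}M_0\,y_t(b)\,db\qquad\text{on }(0,L).\label{eq:G}
\end{align}
If $y_t(b)$ is replaced by $T_bf$, then both integrals tend to zero in $\cH$ as $|t|\to\infty$, by the Riemann--Lebesgue lemma. The first does so for each $a$, and boundedly on $(0,L)$. Gronwall's inequality applied to \eqref{eq:y} therefore gives
\[
\int_0^L\|y_t(a)-T_af\|\,da\to0.
\]
Then \eqref{eq:G} shows that $G_tf\to f$ in $L^2(0,L)$. Since $L$ is arbitrary and $\|G_tf\|=\|f\|$, we conclude that $G_tf\to f$ in $\cH$.

\medskip
\emph{(3): If $s\geq\frac32$, then $\sup_t\kappa(M_t)<\infty$.} On bounded time intervals this follows from Lemma~\ref{lem:kappa}(c), because $h(t)$ is continuous in $\cH^{3/2}$. For large $|t|$, let $P_\pm=\frac12(1\pm J)$. By \eqref{eq:E},
\[
X:=E_t^*R(z)M_tE_t=X_++X_-,\qquad X_\pm=P_\pm R(z\pm it)M_0.
\]
Since $M_0$ anticommutes with $J$, we have $X_\pm=P_\pm X_\pm P_\mp$ and thus $X_\pm^2=0$. It follows that
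\[
\|X^2\|\leq2\,\|R(z+it)M_0\|\,\|R(z-it)M_0\|.
\]
One of the numbers $z\pm it$ has modulus at least $|t|$. So, by Lemma~\ref{lem:kappa}(a), $\|X\|$ is bounded and $\|X^2\|\to0$ as $|t|\to\infty$, both uniformly in $\Re z>0$. The claim follows from $(1-X)^{-1}=(1+X)(1-X^2)^{-1}$.

\medskip
\emph{(4): Scattering.} The operator $E_t$ is unitary and commutes with all weights. Hence
\begin{align*}
\|g(t)-h(t)\|&=\|G_th-h\|,\\
\big\|\rho\,\Gamma_{g(t)-h(t)}\,\rho\big\|_{\HS}&=\big\|\rho\,(G_t\Gamma_hG_t^*-\Gamma_h)\,\rho\big\|_{\HS}.
\end{align*}
The norm $\|h(t)\|_s$ is constant. So if $s\geq\frac32$, then (3) and Proposition~\ref{prop:weighted} bound $G_t$ uniformly on some $\cH^\gamma$ with $\gamma>\alpha$. By (2) and Lemma~\ref{lem:converge}, both quantities above tend to zero as $|t|\to\infty$. In view of \eqref{eq:normequiv}, this is \eqref{eq:scatter}.

\medskip
Theorem~\ref{thm:Conj} is now proved. Taking $\psi=\Phi(u_0)$, we obtain existence, continuous dependence and scattering in Theorem~\ref{thm:Main}. The uniform bound follows from continuity in $t$ and \eqref{eq:scatter}. If $u_0\in\cM^\infty$, then $u-p\in C(\R;H^\infty)$, and the equation gives smoothness in $t$. Only uniqueness remains.

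\medskip
\emph{(5): Uniqueness.} Let $u\in C(I;\cM^{3/2})$ be any solution. By Sobolev embedding and \eqref{eq:matrix}, the functions $\nabla V$, $\Lambda V$ and $\partial_tV$ belong to $C(I;L^2\cap L^3)$. Since $H^1\subset L^6$, the operator $U(t)$ is strongly continuous on $\cH^1$, and $B(t)$ and $\partial_tU(t)$ are strongly continuous from $\cH^1$ to $\cH$. From \eqref{eq:Bphys} and $U^2=1$ we see that $[B,U]$ is multiplication by $\frac12[U,\Lambda V]$. Thus we have the Lax equation
\[
\partial_tU=-i[B,U]\qquad\text{on }\cH^1.
\]

Fix $z>0$, and write $R=R(z)$ and $Y(t)=U(t)R$. The shifts $T_b$ form a strongly continuous contraction semigroup on $\cH^1$, so $R$ is bounded there. Definition \eqref{eq:B} gives $[T_b,B]=\int_0^bT_{b-a}UT_a\,da$. Taking Laplace transforms of this identity and of \eqref{eq:B}, we find that on $\cH^1$
\[
[R,B]=RUR,\qquad\ell_zB=\ell_zY.
\]
Consequently $\partial_tY=-i[B,Y]-iY^2$. Starting from \eqref{eq:final}, we see by induction on $j$ that $g_j=Y^jg$ belongs to $C(I;\cH^1)\cap C^1(I;\cH)$, and that
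\[
\partial_tg_j=-iBg_j-ij\,g_{j+1}.
\]
The matrices $c_j(t)=\ell_zg_j(t)$ therefore satisfy $c_j'=-i(j+1)c_{j+1}$, so that
\[
c_0^{(j)}=(-i)^jj!\,c_j,\qquad|c_j(t)|\leq(2z)^{-\frac12}z^{-j}\|g(t)\|.
\]
Hence $c_0$ is real analytic on $I$, and its Taylor series at $0$ is determined by $u(0)$. So $u(0)$ determines $\ell_zg(t)$ for all $z>0$ and $t\in I$, and therefore it determines $u$. This completes the proof of Theorem~\ref{thm:Main}.

\section{Proof of Theorem~\ref{thm:Stab}}

We combine Theorem~\ref{thm:Main} with the method of energy estimates and $L^q$ decay from \cite{KP,Sh}. By symmetry we consider only $t\geq0$. Let $u=p+v$ be a solution with $v\in C(I;H^\infty)$, not necessarily radial. Put
\[
A(t)=\|v(t)\|_{W^{2,6}},\qquad k(t)=(1+|t|)^{-\frac23}.
\]
Then $A\lesssim\|v\|_{H^3}$, and $A$ controls the $L^\infty$ norms of $v$, $\nabla v$ and $\Lambda v$. The constraint $|u|=1$ reads
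\begin{equation}\label{eq:v3}
v_3=-\tfrac12|v|^2.
\end{equation}
At frequency $\sim N$, the operator $e^{it\Lambda}$ maps $L^{6/5}$ to $L^6$ with norm $\lesssim N^2(1+N|t|)^{-2/3}$, and it maps $\dot H^{2/3}$ to $L^3_tL^6_x$; see \cite{GV}. In particular,
\begin{equation}\label{eq:linear}
\|e^{it\Lambda}f\|_{W^{2,6}}\lesssim k(t)\|f\|_{W^{5,6/5}},\qquad\|e^{it\Lambda}f\|_{L^3_tW^{2,6}}\lesssim\|f\|_{H^3}.
\end{equation}

\begin{lem}\label{lem:energy}
Let $m\geq3$ be an integer, let $u'$ be a second solution in the same class, and let $t_0\leq t$. Then
\begin{gather}
\frac d{dt}\|v\|_{H^m}^2\lesssim_mA^2\|v\|_{H^m}^2,\qquad\frac d{dt}\|u'-u\|_{L^2}^2\lesssim A\|u'-u\|_{L^2}^2,\label{eq:energy}\\
A(t)\lesssim\|e^{i(t-t_0)\Lambda}w(t_0)\|_{W^{2,6}}+A(t)^2+\int_{t_0}^tk(t-\tau)A(\tau)^2\|v(\tau)\|_{H^6}\,d\tau.\label{eq:decay}
\end{gather}
Moreover, every $S^2$ valued datum in $p+H^\infty$ has a unique local solution in this class, which can be continued as long as $\|v\|_{H^3}$ stays bounded.
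\end{lem}

\begin{proof}
For a vector field $y$, antisymmetry gives
\[
\int(u\times\Lambda y)\cdot y\,dx=\frac12\sum_{i,j,l}\varepsilon_{ijl}\int\big([v_i,\Lambda]y_j\big)\,y_l\,dx.
\]
Calder\'on's estimate \cite{Ca} states that $\|[f,\Lambda]\|_{L^2\to L^2}\lesssim\|\nabla f\|_{L^\infty}$. For $y=u'-u$ we have $\partial_ty=y\times\Lambda u'+u\times\Lambda y$, and the second bound in \eqref{eq:energy} follows. Next take $y=\partial_x^\sigma v$ with $|\sigma|\leq m$, and use the Moser estimate
\[
\|[\partial_x^\sigma,f]F\|_{L^2}\lesssim\|\nabla f\|_{L^\infty}\|F\|_{H^{m-1}}+\|f\|_{H^m}\|F\|_{L^\infty}.
\]
We obtain
\begin{equation}\label{eq:trilinear}
\frac d{dt}\|v\|_{H^m}^2\lesssim_m\sum_{\{i,j,l\}=\{1,2,3\}}\|v_i\|_{W^{2,6}}\|v_j\|_{H^m}\|v_l\|_{H^m}.
\end{equation}
Every term contains $v_3$. By \eqref{eq:v3}, $\|v_3\|_{W^{2,6}}\lesssim A^2$ and $\|v_3\|_{H^m}\lesssim A\|v\|_{H^m}$. This proves \eqref{eq:energy}.

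Estimate \eqref{eq:trilinear} does not use the constraint, and its right side is at most $C\|v\|_{H^3}\|v\|_{H^m}^2$. It holds uniformly for the equations $\partial_tv=1_{\Lambda\leq N}\big((p+v)\times\Lambda v\big)$ with truncated data. The usual compactness argument then gives a solution in $C(I;H^\infty)$, on an interval whose length depends only on the $H^3$ norm of the datum. It takes values in $S^2$ because $u\cdot\partial_tu=0$, and it is unique by \eqref{eq:energy}.

Finally, \eqref{eq:w} reads $\partial_tw-i\Lambda w=\mathcal N$, with $\mathcal N=i(v_3\Lambda w-w\Lambda v_3)$. The product rule in Sobolev spaces and \eqref{eq:v3} give $\|v_3\|_{W^{1,3}}\lesssim A^2$ and $\|v_3\|_{W^{6,3/2}}\lesssim A\|v\|_{H^6}$. Hence
\begin{equation}\label{eq:N}
\|\mathcal N\|_{W^{5,6/5}}\lesssim\|v_3\|_{W^{6,3/2}}\|w\|_{W^{1,6}}+\|v_3\|_{W^{1,3}}\|w\|_{H^6}\lesssim A^2\|v\|_{H^6}.
\end{equation}
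Since $A\lesssim\|w\|_{W^{2,6}}+A^2$, Duhamel's formula and \eqref{eq:linear} yield \eqref{eq:decay}.
\end{proof}

Let $u^\circ$ be the global solution with datum $u^\circ_0$. By Theorem~\ref{thm:Main}, the number $K=1+\sup_t\|v^\circ(t)\|_{H^6}$ is finite. Constants may depend on $u^\circ$ from here on.

\medskip
\emph{(1): Decay of the radial solution.} We claim that $A^\circ\in L^2(0,\infty)$. From \eqref{eq:scatter} with $s=3$, from \eqref{eq:linear} and by density, we get
\[
A^\circ(t_0)+\big\|e^{i(t-t_0)\Lambda}w^\circ(t_0)\big\|_{L^3([t_0,\infty);W^{2,6})}\to0\qquad\text{as }t_0\to\infty.
\]
In particular, the term $A^\circ(t)^2$ in \eqref{eq:decay} can be absorbed for large $t$. By the Hardy--Littlewood--Sobolev inequality, convolution with $k$ maps $L^{3/2}$ to $L^3$ and $L^{6/5}$ to $L^2$. The first of these bounds gives, uniformly in $t_1>t_0$,
\[
\|A^\circ\|_{L^3(t_0,t_1)}\lesssim o(1)+\|A^\circ\|_{L^3(t_0,t_1)}^2\qquad\text{as }t_0\to\infty.
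\]
So $A^\circ\in L^3(0,\infty)$, by continuity in $t_1$. Now use \eqref{eq:decay} with initial time $0$. Since $k\in L^2$ and $w^\circ(0)\in W^{5,6/5}$, the second bound gives, for large $t_0$,
\[
\|A^\circ\|_{L^2(t_0,t_1)}\leq C(t_0)+C\|A^\circ\|_{L^3(t_0,\infty)}\|A^\circ\|_{L^2(t_0,t_1)}.
\]
The last term can be absorbed if $t_0$ is large enough. This proves the claim.

\medskip
\emph{(2): The perturbed solution on a bounded interval.} Let $X=L^2\cap L^\infty$, and let $\delta>0$ be small. By (1), the function $k+k*\big(1_{[0,\infty)}(A^\circ)^2\big)$ is square integrable and vanishes at infinity. Choose $t_0$ so large that its norm in $X(t_0,\infty)$ is at most $\delta$, and that $A^\circ(t_0)\leq\delta$.

As long as $t\leq t_0$ and $\|u-u^\circ\|_{H^6}\leq1$, the estimates \eqref{eq:energy} give $\|v\|_{H^7}\leq C(t_0)$ and $\|u-u^\circ\|_{L^2}\leq C(t_0)\epsilon$. By interpolation, $\|u-u^\circ\|_{H^6}\leq C(t_0)\epsilon^{1/7}$. Hence, if $\epsilon$ is small, $u$ exists on $[0,t_0]$ and
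\[
\sup_{[0,t_0]}\|v\|_{H^6}\leq K,\qquad A(t_0)\leq2\delta,\qquad\big\|A^2-(A^\circ)^2\big\|_{L^1(0,t_0)}\leq\delta.
\]

\medskip
\emph{(3): Large times.} Suppose that $u$ exists on $[t_0,t_1]$ and that $\|v\|_{H^6}\leq2K$ there. We use \eqref{eq:decay} with initial time $0$, together with $\|k*f\|_X\lesssim\|f\|_{L^1}$. By (2), this gives
\[
\|A\|_{X(t_0,t_1)}\leq C_0\big(\delta+\|A\|_{X(t_0,t_1)}^2\big),
\]
where $C_0\geq2$ depends only on $u^\circ$. If $\delta$ is small in terms of $C_0$, then continuity in $t_1$ gives $\|A\|_{X(t_0,t_1)}\leq2C_0\delta$, and \eqref{eq:energy} improves the assumed bound to $\|v\|_{H^6}\leq\frac32K$. Therefore $u$ is global and $A\in L^2(0,\infty)$. By \eqref{eq:energy} again, $v$ is bounded in every $H^m$.

By \eqref{eq:N}, $\mathcal N\in L^1_tL^2_x$. So $e^{-it\Lambda}w(t)$ has a limit $\psi_+$ in $L^2$, and by interpolation in every $H^m$. Finally, $A$ is Lipschitz and square integrable, so it tends to zero. Hence $\|v_3\|_{H^m}\lesssim A\|v\|_{H^m}\to0$, and Theorem~\ref{thm:Stab} follows.

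\end{document}
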